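\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}^{N-1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\card}{card}

\title{Good access to the free surface and classical minimizers for epitaxially strained films in any dimension}
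\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the variational model for an epitaxially strained elastic film has classical minimizers in every dimension. Every weak minimizer is essentially the open subgraph of a lower semicontinuous profile, Korn's inequality holds on this set, and the displacement belongs to $H^1$. This was known in the plane. The main tool is a Korn inequality for sets whose surface energy cannot be lowered by removing material.
\end{abstract}

\tableofcontents

\section{Introduction}

A crystalline film grown on a substrate with a different lattice spacing is under strain, which it can relieve by roughening its surface. Let $N\ge2$, $\T=\R^{N-1}/\mathbb Z^{N-1}$ and $X=\T\times\R$. A periodic film is described by a lower semicontinuous profile $h\ge0$ on $\T$. Together with the substrate it occupies the open set $\Omega_h=\{(x',x_N)\in X: x_N<h(x')\}$, and its energy is
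\begin{equation}\label{energy}
\int_{\Omega_h}W(e(u)-E_0)\,dx+\HH(\partial^*\Omega_h)+2\HH(\Omega_h^1\sm\Omega_h).
\end{equation}
The displacement $u\in H^1_{\rm loc}(\Omega_h;\R^N)$ vanishes in $\{x_N<-1\}$, $e(u)$ is its symmetric gradient, and $W(\xi)=\mathbf C\xi:\xi$ is a positive definite quadratic form on symmetric matrices. The mismatch strain $E_0$ is a fixed symmetric matrix in $\{x_N>0\}$ and vanishes below. The set $\Omega_h^1$ consists of the points of density one, so the last term measures the vertical cuts in the film. They count twice because they are limits of narrow valleys. One minimizes \eqref{energy} under the constraint $\int_\T h=m>0$.

For $N=2$, existence of minimizers goes back to Bonnetier and Chambolle \cite{BC}. Their regularity was studied by Fonseca, Fusco, Leoni and Morini \cite{FFLM}, building on \cite{CL}. These works rely on the fact that the free surface is a connected curve. For $N\ge3$, Chambolle and Solci \cite{CS} relaxed a version of the problem in which the bulk energy controls the full gradient. Crismale and Friedrich \cite{CF} treated linear elasticity and obtained weak minimizers with $h\in BV$ and $u\in GSBD$. To our knowledge, it has remained open whether such a film is an open set, whether $\nabla u$ is square integrable, and whether \eqref{energy} has a minimizer at all in the physical dimension $N=3$. Control on the geometry has instead been obtained by adding a curvature term \cite{FFLM2,FKZ}, or by dropping the graph constraint \cite{KP}.

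For cracks, the passage from weak to classical minimizers rests on density estimates in balls \cite{DCL,CCI,FLS}. This method does not apply here, because competitors must be subgraphs. One cannot cut a ball out of the film, nor heal a crack without healing everything below it. A priori, the film could be pierced by a dense family of thin and deep shafts.

We solve this problem by adapting an idea of Labourie, Lamberti and Lemenant \cite{LLL}, which has its origin in the work of Bonnet and David \cite{BD}. For planar Griffith minimizers, they show that each component of a blow-up limit contains large disks. By compactness, every point can then be joined to a point twice as far from the crack. Iteration gives escape paths, John domains and Korn's inequality.

In our setting the material is only a Borel set $A$, called a solid, with a surface measure $\sigma_A$ as in \eqref{energy}. Since $A$ may have empty interior, we replace points by \emph{good balls}, which are almost filled by $A$ and carry little surface. We replace paths by \emph{chains} of balls, in which consecutive balls are joined by many unobstructed segments (see Section~\ref{prelim} for the definitions). The only consequence of minimality needed at this stage is the trace inequality
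\begin{equation}\label{trace}
\int\varphi\,d\sigma_A\le\int_A\bigl(|\nabla\varphi|+\Lambda\varphi\bigr)\,dx .
\end{equation}
We say that it holds in an open set $U$ if it holds for all Lipschitz functions $\varphi\ge0$ with compact support in $U$.

\begin{proposition}\label{escape}
There is $\kappa\ge2$, depending only on $N$, with the following property. If a solid $A$ satisfies \eqref{trace} in $B(x,\kappa r)$ with $\Lambda\kappa r\le1$, and if $B(x,r)$ is good, then there is a $\kappa$-chain from $B(x,r)$ to a good ball of radius $2r$.
\end{proposition}

Iterating this step yields a Korn inequality. We write $\U(A)$ for the space of displacements that do not jump inside $A$.

\begin{theorem}\label{korn}
There are $L$, $C$, $n_0$, depending only on $N$, with the following property. Let $A$ be a solid satisfying \eqref{trace} in $B(x_0,Lr)$ with $\Lambda Lr\le1$. For every $u\in\U(A)$ there are at most $n_0$ rigid motions $a_i$ such that
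\[
\int_{A\cap B(x_0,r)}\Bigl(\min_i|\nabla u-\nabla a_i|^2+r^{-2}\min_i|u-a_i|^2\Bigr)dx\le C\int_{B(x_0,Lr)}|e(u)|^2\,dx .
\]
\end{theorem}

With this inequality we can fill the thin shafts, which leads to our main result.

\begin{theorem}\label{main}
Let $N\ge2$ and $m>0$. The film problem has weak minimizers. For each weak minimizer $(u,A)$ there is a bounded lower semicontinuous profile $h$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\HH(A\triangle\Omega_h)=0$, and $(u,h)$ minimizes \eqref{energy} under the constraint $\int_\T h=m$;
\item the topological boundary $\partial\Omega_h$ is rectifiable, has finite measure, and coincides with $\partial^*\Omega_h\cup(\Omega_h^1\sm\Omega_h)$ up to an $\HH$-null set;
\item every $v\in H^1_{\rm loc}(\Omega_h;\R^N)$ vanishing in $\{x_N<-1\}$ satisfies
\[
\int_{\Omega_h}\bigl(|v|^2+|\nabla v|^2\bigr)dx\le C\int_{\Omega_h}|e(v)|^2dx,\qquad C=C(N,W,E_0,m).
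\]
\end{enumerate}
In particular, $u\in H^1(\Omega_h;\R^N)$.
\end{theorem}

We do not address the smoothness of $\partial\Omega_h$. The reason why the scheme of \cite{LLL} works here in all dimensions is the factor $2$ in \eqref{energy}. If a piece of material is enclosed by cuts, removing it halves the cost of its boundary. This gain is absent from the Griffith energy.

The same gain is available in the model for material voids of \cite{BCS,CF}, which has no graph constraint. There we also obtain boundedness.

\begin{corollary}\label{voids}
Let $N\ge2$ and let $(u,A)$ be a local minimizer of the void energy in an open set $U\subset\R^N$. Then $u\in L^\infty_{\rm loc}(U)$ and $\nabla u\in L^2_{\rm loc}(U)$.
\end{corollary}

Section~\ref{prelim} collects definitions and tools. Proposition~\ref{escape} is proved in Section~\ref{secEscape}, and Theorem~\ref{korn} and Corollary~\ref{voids} in Section~\ref{secKorn}. In Section~\ref{secWeak} we construct weak minimizers and show that they satisfy \eqref{trace}. Section~\ref{secMain} completes the proof of Theorem~\ref{main}.

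\section{Preliminaries and notation}\label{prelim}

We write $B(x,r)$ for an open ball, $B_r=B(0,r)$ and $\lambda B(x,r)=B(x,\lambda r)$. Balls of $X$ with radius at most $1/4$ are identified with Euclidean balls. The sets $A^1$ and $A^0$ consist of the points where $A$ has density $1$ and $0$, and $\partial^*A$ is the complement of their union. A rigid motion is an affine map with skew-symmetric gradient. In Sections \ref{prelim}--\ref{secKorn}, constants depend only on $N$ unless stated otherwise.

We often use the following standard fact. A polynomial of degree at most two is bounded on a ball by a multiple of its supremum on any subset of given relative measure.

\subsection{Solids and displacements}

\begin{definition}
A \emph{solid} in an open set $U$ is a Borel set $A\subset A^1$ of locally finite perimeter such that the measure
\[
\sigma_A=\HH\res\partial^*A+2\HH\res(A^1\sm A)
\]
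is locally finite. We set $K_A=\partial^*A\cup(A^1\sm A)$, so that $U$ is the disjoint union of $A$, $K_A$ and $A^0$. We let $\U(A)$ be the set of $u\in GSBD_{\rm loc}(U)$ such that $u=0$ a.e.\ outside $A$, $e(u)\in L^2_{\rm loc}(U)$ and $\HH(J_u\cap A)=0$.
\end{definition}

We recall the description by slices \cite[Section 3.11]{AFP}, \cite{DM}. For every direction $\xi$, almost every line parallel to $\xi$ meets $K_A$ in a locally finite set. Each complementary interval lies in $A$ or in $A^0$, and the type changes exactly at the points of $\partial^*A$. On these intervals $u\cdot\xi$ is absolutely continuous, with derivative $e(u)\xi\cdot\xi$. Conversely, this property characterizes $\U(A)$ among functions vanishing outside $A$.

In particular, $\U(A)$ is a vector space, closed under $L^2$ convergence of $u$ and $e(u)$. If $A$ is open, it contains the extension by zero of every $u\in H^1_{\rm loc}(A)$ with $e(u)\in L^2(A)$. If $\tilde A\subset A$ is a solid and $u\in\U(A)$, then $u\mathbf 1_{\tilde A}\in\U(\tilde A)$.

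\subsection{Films and minimizers}

\begin{definition}
A \emph{film} is a solid $A$ in $X$ such that $\{x_N<0\}\subset A$, $A-te_N\subset A$ for all $t\ge0$, and $\sigma_A(X)$ and $\vol(A):=|A\cap\{x_N>0\}|$ are finite. A pair $(u,A)$ is \emph{admissible} if $A$ is a film, $u\in\U(A)$ vanishes in $\{x_N<-1\}$, and
\[
\F(u,A):=\int_AW(e(u)-E_0)\,dx+\sigma_A(X)<\infty .
\]
A \emph{weak minimizer} minimizes $\F$ among admissible pairs with $\vol(A)=m$.
\end{definition}

This is the relaxed formulation of \cite{CS,CF}, written for a periodic film on an elastic substrate and with the cuts recorded in the set $A$. The open films are the sets $\Omega_h$ of finite volume and surface energy, and for them $\F$ equals \eqref{energy}. For any film,
\begin{equation}\label{translate}
u\in\U(A)\quad\Longrightarrow\quad u(\cdot-te_N)\mathbf 1_A\in\U(A)\quad\text{for all }t\ge0 .
\end{equation}

Now let $A$ be a solid in $U\subset\R^N$, $u\in\U(A)$, and let $E_0$ be any bounded field. We call $(u,A)$ a \emph{local minimizer of the void energy} if there is $\Lambda\ge0$ such that no compactly supported change to a pair $(\tilde u,\tilde A)$ of the same kind lowers $\int_AW(e(u)-E_0)+\sigma_A$ by more than $\Lambda|A\triangle\tilde A|$.

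\subsection{Density estimates}

Suppose that \eqref{trace} holds in $B(x,r)$ with $\Lambda r\le1$, and let $v(t)=|A\cap B(x,t)|$. Radial test functions give $\sigma_A(B(x,t))\le v'(t)+\Lambda v(t)$ for a.e.\ $t<r$. Hence
\begin{equation}\label{upper}
\sigma_A(B(x,r))\le Cr^{N-1}.
\end{equation}
The isoperimetric inequality also gives $N|B_1|^{1/N}v^{1-1/N}\le2v'+\Lambda v$, where $\Lambda v\le|B_1|^{1/N}v^{1-1/N}$. After integration,
\begin{equation}\label{lower}
|A\cap B(x,r)|\ge cr^N\qquad\text{if $v(t)>0$ for all $t>0$.}
\end{equation}

\subsection{Good balls}

The \emph{defect} of a ball $B$ of radius $r$ is
\[
d(B)=\frac{|B\sm A|}{|B|}+\frac{\sigma_A(B)}{r^{N-1}} .
\]
We use the following result of Cagnetti, Chambolle and Scardia \cite{CCS}.

\begin{theorem}\label{CCS}
Let $1<p<\infty$, let $B$ be a ball and let $u\in GSBD(B)$ with $e(u)\in L^p$ and $\HH(J_u)<\infty$. Then $u$ has an approximate gradient $\nabla u$ almost everywhere, and there is $v\in W^{1,p}(B;\R^N)$ such that
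\[
|\{u\ne v\}|\le C\HH(J_u)^{N/(N-1)},\qquad\|e(v)\|_{L^p(B)}\le C\|e(u)\|_{L^p(B)},
\]
with $C=C(N,p)$.
\end{theorem}

Fix $q=3/2$. For $u\in\U(A)$ we write $f=|e(u)|$ and $f_B=(\fint_Bf^q)^{1/q}$. Apply Theorem~\ref{CCS} with $p=q$, then the inequalities of Korn and Chebyshev. We obtain a constant $C_0\ge2$ and, for each ball $B$ of radius $r$, a rigid motion $a_B$ with gradient $R_B$ such that
\begin{equation}\label{fit}
\Bigl|\Bigl\{x\in B:|\nabla u-R_B|+\frac{|u-a_B|}r>\frac C\theta f_B\Bigr\}\Bigr|\le\bigl(C_0d(B)+\theta\bigr)|B|\qquad\text{for all }\theta\in(0,1).
\end{equation}

A ball is \emph{good} if $d(B)\le\delta$. The constant $\delta=\delta(N)$ is fixed in Lemma~\ref{local}, and it satisfies $(C_0+1)\delta\le2^{-N-3}$. Thus, if two good balls $B,B'$ of radius $r$ have centers at distance at most $r/2$, then \eqref{fit} gives
\begin{equation}\label{overlap}
\sup_B|a_B-a_{B'}|\le Cr(f_B+f_{B'}).
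\end{equation}

\subsection{Chains}

For two balls $B,B'$, let $p(B,B')$ be the proportion of pairs $(x,y)\in B\times B'$ such that the segment $[x,y]$ does not meet $K_A$.

\begin{definition}
A \emph{$\kappa$-chain} from $B=B(x,r)$ to $B'$ is a sequence $B=D_0,\dots,D_n=B'$ of balls contained in $\kappa B$, with radii at least $r/\kappa$ and $n\le\kappa$, such that
\begin{equation}\label{link}
p(D_i,D_{i+1})\ge C_0\bigl(d(D_i)+d(D_{i+1})\bigr)+\kappa^{-1}\qquad\text{for }0\le i<n.
\end{equation}
\end{definition}

Chains transmit rigid motions. The use of segments for this purpose is in the spirit of \cite{CCF}.

\begin{lemma}\label{chain}
If there is a $\kappa$-chain from $B=B(x,r)$ to $B'$, then for every $u\in\U(A)$,
\[
|R_B-R_{B'}|+r^{-1}\sup_{\kappa B}|a_B-a_{B'}|\le C(\kappa)f_{\kappa B}.
\]
\end{lemma}

\begin{proof}
It suffices to compare two consecutive balls $D,D'$. For almost every $(y,z)\in D\times D'$ with $[y,z]\cap K_A=\emptyset$,
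\[
|(u(z)-u(y))\cdot(z-y)|\le|z-y|\int_{[y,z]}f\,d\mathcal H^1 .
\]
The mean of the right-hand side over $D\times D'$ is at most $C(\kappa)r^2f_{\kappa B}$. We combine Chebyshev's inequality, \eqref{fit} with $\theta=1/(6\kappa)$, and \eqref{link}. For a proportion at least $1/(2\kappa)$ of the pairs, this gives
\[
|(a_{D'}(z)-a_D(y))\cdot(z-y)|\le C(\kappa)r^2f_{\kappa B}.
\]
As $a_{D'}$ is rigid, the expression on the left is the polynomial $(a_{D'}-a_D)(y)\cdot(z-y)$. The bound therefore extends to $\kappa B\times\kappa B$, and the lemma follows.
\end{proof}

To estimate $p(B,B')$, consider the continuous, compactly supported function
\[
\psi(w)=\frac1{|B||B'|}\int_0^1\!\!\int_{\R^N}|z|\,\mathbf 1_B(w-tz)\,\mathbf 1_{B'}(w+(1-t)z)\,dz\,dt .
\]
For every Borel set $\Sigma$ of locally finite $\HH$ measure,
\begin{equation}\label{count}
\fint_B\fint_{B'}\card(\Sigma\cap[x,y])\,dy\,dx\le\int_\Sigma\psi\,d\HH .
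\end{equation}
Indeed, put $y=x+z$, integrate along the lines parallel to $z$, and use that orthogonal projections do not increase $\HH$, counted with multiplicity. If $\Sigma$ is a hyperplane with normal $\nu$ separating $B$ from $B'$, the same computation gives
\begin{equation}\label{plane}
\int_\Sigma\psi\,d\HH=\fint_B\fint_{B'}\frac{|y-x|}{|(y-x)\cdot\nu|}\,dy\,dx .
\end{equation}

\section{Escape chains}\label{secEscape}

\subsection{The accessible set in a blow-up limit}

Suppose that Proposition~\ref{escape} fails. After rescaling, there are solids $A_k$ satisfying \eqref{trace} in $B(0,k)$ with $\Lambda\le1/k$, for which $B_1$ is good but no $k$-chain leads from $B_1$ to a good ball of radius $2$. By \eqref{upper}, along a subsequence $A_k\to A_\infty$ in $L^1_{\rm loc}(\R^N)$ and $\sigma_{A_k}\rightharpoonup\mu$. We have
\begin{equation}\label{limit}
\mu(B(x,r))\le Cr^{N-1},\qquad\mu\ge\HH\res\partial^*A_\infty,\qquad\int\varphi\,d\mu\le\int_{A_\infty}|\nabla\varphi|\,dx
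\end{equation}
for all balls and all compactly supported Lipschitz functions $\varphi\ge0$. In particular $\mu\ll\HH$.

Let $d_\infty(B)$ be the upper limit of the defects of $B$ with respect to $A_k$. If $B$ has radius $r$, then
\begin{equation}\label{dinfty}
r^{1-N}\mu(B)\le d_\infty(B)-\frac{|B\sm A_\infty|}{|B|}\le r^{1-N}\mu(\overline B).
\end{equation}
Write $B\sim B'$ if, for some $\kappa$ and all large $k$, there is a $\kappa$-chain from $B$ to $B'$ with respect to $A_k$. This is an equivalence relation. By \eqref{link}, a ball that is equivalent to a different ball has $d_\infty\le1/2$. We will reach a contradiction by finding a ball $B\sim B_1$ of radius $2$ with $d_\infty(B)<\delta$.

Call $x$ \emph{regular} if $d_\infty(B(x,t))\to0$ as $t\to0$. Regular points belong to $A^1_\infty$, and almost every point of $A_\infty$ is regular.

\begin{lemma}\label{local}
There are dimensional constants $0<\delta\le\delta_1$ such that the following holds for every ball $B$ of radius $r$.
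\begin{enumerate}[label=(\alph*)]
\item If $d_\infty(B)\le\delta_1$ and $B'\subset B$ has radius at least $r/2$, then $B'\sim B$.
\item If $d_\infty(B)\le\delta$, then at least half of the points $x\in\frac14B$ are regular and satisfy $B(x,t)\sim B$ for all small $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $\psi\le Cr^{1-N}$. For large $k$, \eqref{count} gives $p(B,B')\ge1-C\delta_1$, and both defects are at most $C\delta_1$. So \eqref{link} holds with $\kappa=2$ if $\delta_1$ is small.

For (b), apply the weak type estimate for the maximal function to the measure $\mathbf 1_{B\sm A_\infty}dx+r\mu\res B$. By \eqref{dinfty}, all $x\in\frac14B$ outside a set of measure $C\delta\delta_1^{-1}|B|$ satisfy $d_\infty(B(x,t))\le\delta_1$ for every $t\le r/2$. Almost all such points belong to $A_\infty$ and are regular. Repeated use of (a) gives $B(x,t)\sim B$ for $t\le r/2$. It remains to take $\delta$ small.
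\end{proof}

By (a), all small balls centered at a regular point are equivalent. We define the \emph{accessible set}
\[
S=\{x\text{ regular}: B(x,t)\sim B_1\text{ for all small }t\}.
\]
It plays the role of the connected component in \cite{LLL}.

\begin{lemma}\label{perimeter}
The set $S$ has locally finite perimeter, and $|S\cap B_1|>0$.
\end{lemma}

\begin{proof}
Consider a grid of cubes $Q$ of small side $s$, and let $B_Q$ be the ball of radius $\sqrt Ns$ concentric with $Q$. Let $S_s$ be the union of the cubes with $B_Q\sim B_1$. Then $\mathbf 1_{S_s}\to\mathbf 1_S$ almost everywhere. At regular points this follows from Lemma~\ref{local}(a). At points of $A^0_\infty$ it holds because $d_\infty(B_Q)\le1/2$ for the cubes of $S_s$.

Suppose that a cube $Q$ of $S_s$ shares a face with a cube $Q'$ not in $S_s$. Since $B_Q\cup B_{Q'}\subset2B_Q$, we have $d_\infty(2B_Q)>\delta_1$. On the other hand, $A_\infty$ fills at least half of $B_Q$. By \eqref{dinfty}, \eqref{limit} and the relative isoperimetric inequality, $\mu(3B_Q)\ge cs^{N-1}$. Hence the sets $S_s$ have locally bounded perimeter, and so does $S$. The last claim follows from Lemma~\ref{local}(b).
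\end{proof}

\subsection{The cost of enclosing the accessible set}

\begin{lemma}\label{two}
We have $\mu\ge2\HH\res(\partial^*S\cap A^1_\infty)$.
\end{lemma}

\begin{proof}
By \eqref{limit}, $\mu\res\partial^*S$ has a bounded density $\Theta$ with respect to $\HH$. The rest of $\mu$ has zero $(N-1)$-density at almost every point of $\partial^*S$. Thus, at $\HH$-a.e.\ $x\in\partial^*S\cap A_\infty^1$, the blow-ups of $S$ converge to a half-space with outer normal $\nu$, and those of $\mu$ converge to $\Theta(x)\HH\res\nu^\perp$.

Assume that $\Theta(x)<2$ at such a point. Choose $\rho\in(0,1/2)$ such that
\[
\beta:=\frac{\Theta(x)}2\,\frac{1+\rho}{1-\rho}<1,
\]
and set $B^\pm_t=B(x\pm t\nu,\rho t)$. Then $d_\infty(B^\pm_t)\to0$ as $t\to0$.

Almost every segment that has both endpoints in $A_k$ and meets $K_{A_k}$ either meets $A_k^1\sm A_k$, or meets $\partial^*A_k$ at least twice. Let $\psi_t$ be the kernel associated with the balls $B^\pm_t$. By \eqref{count} and the definition of $\sigma_{A_k}$,
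\[
\limsup_{k\to\infty}\bigl(1-p(B^-_t,B^+_t)\bigr)\le d_\infty(B_t^-)+d_\infty(B_t^+)+\frac12\int\psi_t\,d\mu .
\]
By scaling and \eqref{plane}, the limit of the right-hand side as $t\to0$ is at most $\beta$. Hence $B^-_t\sim B^+_t$ for small $t$.

The proportion of $S$ in $\frac14B_t^-$ tends to one, so Lemma~\ref{local}(b) gives $B^-_t\sim B_1$. Therefore $B^+_t\sim B_1$, and the same lemma shows that $S$ fills half of $\frac14B^+_t$. This is impossible for small $t$, since $\nu$ is the outer normal.
\end{proof}

\subsection{Construction of escape chains}

\begin{proposition}[Corkscrew condition]\label{corkscrew}
For every $\eps>0$ there is a ball $B$ of radius $2$ with $|B\sm S|+\mu(\overline B)\le\eps$.
\end{proposition}

\begin{proof}
We first show that every bounded set $E\subset A^1_\infty$ of finite perimeter satisfies
\begin{equation}\label{outer}
\mu(\partial^*E)\le\HH(\partial^*E\cap A^1_\infty).
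\end{equation}
Let $\chi_s$ be a standard radial mollifier, $g_s=\chi_s*\mathbf 1_E$ and $\varphi_s=\min(1,2g_s)$. Then $\varphi_s\to1$ at $\HH$-a.e.\ point of $\partial^*E$, and
\[
\int_{A_\infty}|\nabla\varphi_s|\,dx\le2\int_{\partial^*E}\chi_s*\mathbf 1_{A_\infty\cap\{g_s<1/2\}}\,d\HH .
\]
At almost every $x\in\partial^*E$, the sets $s^{-1}(\{g_s<1/2\}-x)$ converge to the outer half-space. The last integrand therefore tends to $1/2$ if $x\in A^1_\infty$. At almost every other $x$, the sets $A_\infty$ and $E$ have the same blow-up, and the integrand tends to $0$. Now \eqref{outer} follows from \eqref{limit}.

Take $E=S\cap B_R$ and let $v(R)=|S\cap B_R|$. Set
\[
I=\HH(\partial^*S\cap A^1_\infty\cap B_R),\qquad J=\HH(\partial^*S\cap\partial^*A_\infty\cap B_R).
\]
For a.e.\ $R$, Lemma~\ref{two}, \eqref{limit} and \eqref{outer} give $2I+J\le I+v'(R)$, that is,
\[
\HH(\partial^*S\cap B_R)\le v'(R)\le CR^{N-1}.
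\]
The isoperimetric inequality yields $v^{1-1/N}\le Cv'$. Since $v(1)>0$, we obtain $v(R)\ge cR^N$ for $R\ge2$. On the other hand,
\[
\int_{S\cap B_R}\Bigl(|B(y,2)\sm S|+\mu\bigl(\overline{B(y,2)}\bigr)\Bigr)dy\le C\HH(\partial^*S\cap B_{R+3})+C\mu(B_{R+3})\le CR^{N-1}.
\]
For large $R$, some $y\in S\cap B_R$ gives the required ball.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{escape}]
For small $\eps$, the ball $B$ of Proposition~\ref{corkscrew} has $d_\infty(B)<\delta$, and $S$ fills more than half of $\frac14B$. By Lemma~\ref{local}(b), $B\sim B_1$. For large $k$, the ball $B$ is thus good for $A_k$ and is reached from $B_1$ by a $k$-chain. This is a contradiction.
\end{proof}

\section{Korn type estimates}\label{secKorn}

\subsection{The local inequality}

We now prove Theorem~\ref{korn}. Let $Q_0$ be the cube with center $x_0$ and half-side $r$. Put $\lambda=\kappa+\sqrt N$ and $L=2\lambda$. For a dyadic subcube $Q$ of $Q_0$ with center $x_Q$ and half-side $r_Q$, set $Q^*=B(x_Q,Lr_Q)$. These balls are nested in the same way as the cubes. Let $\BB(Q)$ be the family of good balls of radius $r_Q$ whose centers lie within distance $\lambda r_Q$ of $x_Q$.

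Let $\hat Q$ be the parent of $Q$ and let $B\in\BB(Q)$. Then $\kappa B\subset Q^*$. By Proposition~\ref{escape} and Lemma~\ref{chain}, there is $\hat B\in\BB(\hat Q)$ such that
\begin{equation}\label{step}
|R_B-R_{\hat B}|+r_Q^{-1}\sup_{Q^*}|a_B-a_{\hat B}|\le Cf_{Q^*}.
\end{equation}
Select a maximal subfamily of $\BB(Q_0)$ with $r/2$-separated centers, and let $a_i$ be the corresponding rigid motions. Their number is at most $n_0(N)$. By \eqref{overlap}, each $a_B$ with $B\in\BB(Q_0)$ differs from some $a_i$ by at most $Crf_{Q_0^*}$ on $Q_0^*$.

\begin{lemma}\label{poincare}
For a.e.\ $x\in A\cap Q_0$,
\begin{equation}\label{pointwise}
\min_i|u(x)-a_i(x)|\le C\sum_{Q\ni x}r_Qf_{Q^*}.
\end{equation}
Consequently, with $s=2N/(N-1)>2$,
\begin{equation}\label{Ls}
\bigl\|\min_i|u-a_i|\bigr\|_{L^s(A\cap Q_0)}\le Cr^{1/2}\|f\|_{L^2(Q_0^*)}.
\end{equation}
\end{lemma}

\begin{proof}
For a.e.\ $x\in A\cap Q_0$, the ball $B$ inscribed in a small cube $Q\ni x$ is good. By \eqref{fit} and approximate continuity, $a_B(x)\to u(x)$ as $Q$ shrinks. Starting from $B$, we apply \eqref{step} until we reach $\BB(Q_0)$. This proves \eqref{pointwise}.

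Consider the function $\sum_{r_Q=\rho}f_{Q^*}\mathbf 1_Q$. Its $L^2$ norm is at most $C\|f\|_{L^2(Q_0^*)}$, and its $L^\infty$ norm is at most $C\rho^{-N/2}\|f\|_{L^2(Q_0^*)}$. So its $L^s$ norm is at most $C\rho^{-1/2}\|f\|_{L^2(Q_0^*)}$. Summing over $\rho=2^{-j}r$ gives \eqref{Ls}.
\end{proof}

For the rotations, the increments in \eqref{step} are not summable. We use instead the good-$\lambda$ method of Burkholder and Gundy \cite{BG}. Let
\[
\mathcal R=\{R_B:B\in\BB(Q_0)\},\qquad\Phi(Q)=\sup_{B\in\BB(Q)}\dist(R_B,\mathcal R),
\]
with $\sup\emptyset=0$. Then $\Phi(Q_0)=0$, and \eqref{step} gives
\begin{equation}\label{parent}
\Phi(Q)\le\Phi(\hat Q)+Cf_{Q^*}.
\end{equation}
We denote by $\mathcal M$ the Hardy--Littlewood maximal operator.

\begin{lemma}\label{most}
For each $\theta\in(0,1)$ there is $C_\theta$ with the following property. In every dyadic cube $Q$, all points $x$ outside a set of measure $\theta|Q|$ satisfy
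\[
\Phi(Q')\le\Phi(Q)+C_\theta f_{Q^*}\qquad\text{whenever }x\in Q'\subset Q .
\]
\end{lemma}

\begin{proof}
Let $\eps>0$ be small, depending on $\theta$. Consider the $2^{kN}$ descendants $P$ of $Q$ of generation $k$. By \eqref{upper}, at most $C\eps^{-1}2^{k(N-1)}$ of them have $\sigma_A(P^*)>\eps r_P^{N-1}$. We fix $k$ so that these cover at most $\theta|Q|/2$, and discard them. Cubes $Q'$ of generation at most $k$ are handled by \eqref{parent}, and $f_{P^*}\le C_\theta f_{Q^*}$. It thus suffices to prove the claim, with $\theta/2$, in each remaining cube $P$.

By the relative isoperimetric inequality, either $|P^*\cap A|\le C\eps|P|$ or $d(P^*)\le C\eps$. In the first case let $Z=P^*\cap A$. In the second case let
\[
Z=\{y\in P^*:|\nabla u(y)-R_{P^*}|>C\eps^{-1}f_{P^*}\}.
\]
In both cases $|Z|\le C\eps|P|$, by \eqref{fit} in the second. Let $c$ be a small dimensional constant. If $\eps$ is small, all $x\in P$ outside a set of measure $\theta|P|/2$ satisfy
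\[
\mathcal M\mathbf 1_Z(x)\le c,\qquad\mathcal M(f^q\mathbf 1_{P^*})(x)\le C_\theta f_{P^*}^q .
\]
For such a point, let $x\in Q'\subset P$ and $B\in\BB(Q')$. Then $B\subset P^*$, $|B\cap Z|\le|B|/4$ and $f_B\le C_\theta f_{P^*}$.

In the first case such a ball cannot be good, so $\Phi(Q')=0$. In the second case \eqref{fit} gives $|R_B-R_{P^*}|\le C_\theta f_{P^*}$. This applies in particular to the ball inscribed in $P$, which is good for small $\eps$. Hence $\Phi(Q')\le\Phi(P)+C_\theta f_{P^*}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{korn}]
Let $\Phi^*(x)=\sup_{Q\ni x}\Phi(Q)$ and $g=\mathcal M(f^q\mathbf 1_{Q_0^*})^{1/q}$. Since $q<2$, we have $\|g\|_{L^2}\le C\|f\|_{L^2(Q_0^*)}$.

For $t>0$, the set $\{\Phi^*>t\}$ is the union of the maximal cubes $Q$ with $\Phi(Q)>t$, and these satisfy $\Phi(\hat Q)\le t$. If such a cube contains a point where $g\le\eta t$, then $f_{Q^*}\le C\eta t$. Take $\theta=1/8$ and then $\eta$ small. By \eqref{parent} and Lemma~\ref{most},
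\[
|\{\Phi^*>2t\}|\le\tfrac18|\{\Phi^*>t\}|+|\{g>\eta t\}| .
\]
We multiply by $t$, integrate over $(0,T)$, absorb the first term on the right and let $T\to\infty$. This gives $\|\Phi^*\|_{L^2(Q_0)}\le C\|g\|_{L^2}$.

Finally, apply \eqref{fit} to the balls inscribed in small cubes containing $x$. By approximate continuity of $\nabla u$,
\[
\dist(\nabla u(x),\mathcal R)\le\Phi^*(x)+Cg(x)\qquad\text{for a.e. }x\in A\cap Q_0 .
\]
Each element of $\mathcal R$ is within $Cf_{Q_0^*}$ of some $\nabla a_i$, so the gradient estimate follows. The estimate for $u$ follows from \eqref{Ls} and H\"older's inequality.
\end{proof}

Let $B=B(x_0,r)$. If $d(LB)$ is below a dimensional constant, then \eqref{fit} shows that $|a_i-a_{LB}|\le Crf_{LB}$ on $B$ for every $i$. In that case one rigid motion suffices:
\begin{equation}\label{single}
\int_{A\cap B}|u-a_{LB}|^2dx\le Cr^2\int_{LB}|e(u)|^2dx .
\end{equation}

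\subsection{Application to voids}

\begin{proof}[Proof of Corollary~\ref{voids}]
Let $F\subset U$ be a smooth compact set with $\HH(\partial F\cap K_A)=0$. Comparison with $(u\mathbf 1_{A\sm F},A\sm F)$ gives
\[
\int_{A\cap F}W(e(u)-E_0)\,dx+\sigma_A(F)\le\HH(\partial F\cap A)+\Lambda|A\cap F| .
\]
For smooth $\varphi$, Sard's theorem allows us to take $F=\{\varphi\ge t\}$ for a.e.\ $t>0$. The coarea formula then gives \eqref{trace}, which extends to Lipschitz functions by approximation. Taking balls for $F$, we also get $f_{Q^*}\le Cr_Q^{-1/2}$ for small cubes, with $C$ depending on the data. The conclusion follows from Theorem~\ref{korn} and \eqref{pointwise}.
\end{proof}

\subsection{The global inequality on a film}

\begin{proposition}\label{global}
Let $A$ be a film satisfying \eqref{trace} in $X$, with $\vol(A)\le m_0$. There is $C=C(N,\Lambda,m_0)$ such that $A\subset\{x_N<C\}$ and
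\[
\int_A\bigl(|u|^2+|\nabla u|^2\bigr)dx\le C\int_A|e(u)|^2dx
\]
for every $u\in\U(A)$ vanishing in $\{x_N<-1\}$.
\end{proposition}

\begin{proof}
Fix $r$ with $Lr=\min(1/4,1/\Lambda)$. If $x\in A$, then \eqref{lower} applies at every point below $x$. Since the volume is bounded, so is $x_N$.

Cover $\{-1\le x_N\le C\}$ by finitely many balls of radius $r$ and apply Theorem~\ref{korn}. It remains to show that $\sup_B|a_B|\le C\|e(u)\|_{L^2}$ for every good ball $B$ of radius $r$.

Apply \eqref{fit} in $B$ to the functions \eqref{translate} with $t=jr/2$. We find rigid motions $b_j$, with $b_0=a_B$, such that $|u-b_j|\le C\|e(u)\|_{L^2}$ on $B-(jr/2)e_N$ outside a set of measure $2^{-N-2}|B|$. Two consecutive balls contain a common ball of radius $r/2$, so $|b_j-b_{j+1}|\le C\|e(u)\|_{L^2}$ on them. After a bounded number of steps the ball lies in $\{x_N<-1\}$, where $u=0$.
\end{proof}

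\section{Weak minimizers}\label{secWeak}

We will use twice the following remark. Let $\Sigma\subset\T$ be a countable union of Borel sets $\Sigma_j$ with $\HH(\Sigma_j\times(0,1))<\infty$. Invariance under vertical translations gives
\begin{equation}\label{product}
\HH\res(\Sigma\times\R)=\nu\otimes dt,\qquad\text{where }\nu(E)=\HH\bigl((E\cap\Sigma)\times(0,1)\bigr).
\end{equation}
For $E\subset X$ we write $E_{x'}=\{t:(x',t)\in E\}$, and $P(E)$ is the perimeter of $E$ in $X$.

\subsection{The trace inequality for films}

Removing a set from a film does not produce a film. We restore the graph property by letting the remaining material fall down.

\begin{lemma}\label{fall}
Let $A$ be a film such that $\sigma_A(X)\le\sigma_{\tilde A}(X)+\Lambda|A\sm\tilde A|$ for all films $\tilde A\subset A$. Then $A$ satisfies \eqref{trace} in $X$.
\end{lemma}

\begin{proof}
As in the proof of Corollary~\ref{voids}, it suffices to show that
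\begin{equation}\label{setform}
\sigma_A(F)\le\HH(\partial F\cap A)+\Lambda|A\cap F|
\end{equation}
for smooth compact sets $F$ with $\HH(\partial F\cap K_A)=0$. Define
\[
g(x')=|(A\sm F)_{x'}\cap(0,\infty)|,\qquad G=\{x_N<g(x')\},\qquad\tilde A=A\cap G^1 .
\]
Then $\tilde A^1=G^1\subset A^1$ and $|A\sm\tilde A|\le|A\cap F|$. The estimates below show that $\tilde A$ is a film.

Let $H=\{x_N<0\}$ and $E=A\sm F$. By projection, $P(E\cap H)\ge1=P(H)$, so submodularity gives $P(E\cup H)\le P(E)$. Vertical rearrangement does not increase the perimeter. Hence
\begin{equation}\label{fall1}
P(\tilde A)\le P(E\cup H)\le P(E)=\HH(\partial^*A\sm F)+\HH(\partial F\cap A).
\end{equation}

We turn to the cuts $\Gamma=A^1\sm A$. The vertical sections of $A$, $A^1$ and $G^1$ are half-lines. Call their endpoints $\gamma$, $b$ and $\tilde b$, so that $0\le\gamma\le b$ and $\tilde b\le b$. Let $F^\circ$ be the interior of $F$. We claim that, if $b(x')<\infty$,
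\[
\tilde b(x')\le\ell:=|(0,b(x'))\sm F^\circ_{x'}| .
\]
Indeed, $(x',b(x')+\eps)\notin A^1$, so the set $\{\gamma\le b(x')+2\eps\}$ has positive upper density at $x'$. Since $F^\circ$ is open, $g\le\ell+3\eps$ at the points of this set that are close to $x'$. Thus $\tilde b(x')\le\ell+3\eps$, which proves the claim. It follows that
\[
|(\Gamma\cap G^1)_{x'}|=(\tilde b-\gamma)^+\le|(\gamma,b)\sm F^\circ_{x'}|=|(\Gamma\sm F^\circ)_{x'}| .
\]
If $b(x')=\infty$, the inequality between the two outer terms is trivial.

The set $\Sigma=\{\gamma<b\}$ is the union of the sets $\{\gamma<s<t<b\}$ with $s,t$ rational, so \eqref{product} applies to it. Over $\T\sm\Sigma$, the set $\Gamma$ lies on the graph of $b$. Now $b$ is the approximate lower limit of the $BV$ function $\gamma$, and its graph is contained in $\partial^*A$ up to an $\HH$-null set \cite[4.5.9(5)]{Fe}. This part of $\Gamma$ is therefore negligible. Integrating over $\Sigma$, we get
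\begin{equation}\label{fall2}
\HH(\tilde A^1\sm\tilde A)=\HH(\Gamma\cap G^1)\le\HH(\Gamma\sm F).
\end{equation}
Now \eqref{setform} follows from \eqref{fall1}, \eqref{fall2} and the assumption.
\end{proof}

\subsection{Compactness}

We need two known results. The first is due to Dal Maso \cite[Theorem 11.3]{DM}. Let $\Psi\ge0$ be continuous, increasing and unbounded. If $u_k\in GSBD$ and $\int\Psi(|u_k|)+\int|e(u_k)|^2+\HH(J_{u_k})$ is bounded, then a subsequence converges a.e.\ to some $u\in GSBD$, and $e(u_k)\rightharpoonup e(u)$.

The second is the lower semicontinuity of the relaxed void energy \cite{CF} (see also \cite{BCS}). On a ball $B$, the functional
\[
\int_B|e(v)|^2dx+\HH(\partial^*E\cap B)+2\HH(J_v\cap E^1\cap B),\qquad v=v\mathbf 1_E\in GSBD(B),
\]
is lower semicontinuous for the convergence in measure of $v$ and $\mathbf 1_E$. Multiplying $v$ by a small constant, we see that the surface part alone is lower semicontinuous when $e(v)$ stays bounded in $L^2$.

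The next lemma is the version in our setting of the lower bounds in \cite{CS,CF}.

\begin{lemma}\label{compact}
Let $(u_k,A_k)$ be admissible pairs with $\F(u_k,A_k)+\vol(A_k)+\int\Psi(|u_k|)$ bounded, where $\Psi$ is as above and $\Psi(0)=0$. Then there is an admissible pair $(u,A)$, with $K_A$ rectifiable, such that along a subsequence
\[
u_k\to u\text{ a.e.},\qquad|A_k\triangle A|\to0,\qquad\sigma_{A_k}\rightharpoonup\mu\ge\sigma_A,\qquad\F(u,A)\le\liminf_k\F(u_k,A_k).
\]
\end{lemma}

\begin{proof}
The profiles are bounded in $BV(\T)$. Along a subsequence, $|A_k\triangle G|\to0$ for a subgraph $G$, $u_k\to u$ a.e., $e(u_k)\rightharpoonup e(u)$ in $L^2$ and $\sigma_{A_k}\rightharpoonup\mu$. The elastic term is lower semicontinuous. It remains to construct the cuts.

For $t\ge0$ let $J_t=(J_u+te_N)\cap G^1$. We apply the semicontinuity result, in all small balls, to the translates \eqref{translate} of $u_k$. This gives
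\[
\mu\ge\HH\res\partial^*G+2\HH\res J_t .
\]
Let $D$ be a countable union of sets $J_t$ with maximal measure. Then $D$ is rectifiable, $\mu\ge\HH\res\partial^*G+2\HH\res D$, and $\HH(J_t\sm D)=0$ for every $t\ge0$. After removing a null set, $D\subset\{x_N\ge0\}$.

Let $\Sigma=\{x':|D_{x'}|>0\}$, and let $\Gamma$ be the set of $x\in G^1\cap(D\cup(\Sigma\times\R))$ such that
\[
x+te_N\in D\cup(X\sm G^1)\qquad\text{for a.e. }t>0 .
\]
The set $A=G^1\sm\Gamma$ is Borel, contains $\{x_N<0\}$, and is stable under downward translations. By Fubini's theorem, $\HH$-a.e.\ point of $J_u\cap G^1$ belongs to $\Gamma$.

By Eilenberg's inequality \cite[2.10.25]{Fe}, each set $\{x':|D_{x'}|>1/j\}$ has finite $\mathcal H^{N-2}$ measure. Its product with $(0,1)$ then has finite $\HH$ measure, so \eqref{product} applies to $\Sigma$. The set $\Gamma\sm D$ lies in $\Sigma\times\R$ and has negligible vertical sections. Hence $\HH(\Gamma\sm D)=0$. We conclude that $A$ is a film, $u\in\U(A)$, $K_A$ is rectifiable and $\sigma_A\le\mu$.
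\end{proof}

\subsection{Existence}

From now on, constants may depend on $N$, $W$, $E_0$ and $m$.

\begin{proposition}\label{weak}
Weak minimizers exist. There is $\Lambda$ such that every weak minimizer $(u,A)$ satisfies
\begin{equation}\label{lambdamin}
\F(u,A)\le\F(\tilde u,\tilde A)+\Lambda|A\triangle\tilde A|\qquad\text{for all admissible }(\tilde u,\tilde A).
\end{equation}
Moreover, $A$ satisfies \eqref{trace} in $X$ and $K_A$ is rectifiable.
\end{proposition}

\begin{proof}
Let $\F_\Lambda=\F+\Lambda|\vol(\cdot)-m|$, and let $(v_k,E_k)$ be a minimizing sequence for $\F_\Lambda$. Choose $\Psi_k$ as in Lemma~\ref{compact} with $\int\Psi_k(|v_k|)\le1/k$. By that lemma and Fatou's lemma, $\F_\Lambda+\int\Psi_k(|u|)$ has a minimizer $(u_k,A_k)$. These pairs again form a minimizing sequence for $\F_\Lambda$.

Removing material does not increase the bulk terms, so Lemma~\ref{fall} applies to $A_k$. By Proposition~\ref{global}, $(u_k)$ is bounded in $L^2$. A second use of Lemma~\ref{compact} gives a minimizer $(u,A)$ of $\F_\Lambda$.

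We show that $\vol(A)=m$ if $\Lambda$ is large. Comparison with the flat film gives $\F_\Lambda(u,A)\le C$, with $C$ independent of $\Lambda$. We may thus assume that $s:=m/\vol(A)\in[1/2,2]$. Let $\tilde A$ be obtained by stretching $A\cap\{x_N\ge0\}$ vertically by the factor $s$. With $T=\operatorname{diag}(1,\dots,1,1/s)$, set $\tilde u=u$ in $\{x_N<0\}$ and
\[
\tilde u(x)=Tu(Tx)+(1-1/s)\,u_N(x',-x_N)\,e_N\qquad\text{for }x\in\tilde A,\ x_N>0 .
\]
No jump is created on $A\cap\{x_N=0\}$. The first term has symmetric gradient $Te(u)(Tx)T$. The second has $H^1$ norm at most $C|s-1|$, by Korn's inequality in the substrate. Hence $\vol(\tilde A)=m$ and
\[
\F(\tilde u,\tilde A)\le\F(u,A)+C|\vol(A)-m| .
\]
For $\Lambda>C$ this forces $\vol(A)=m$.

The weak minimizers are therefore exactly the minimizers of $\F_\Lambda$. This gives \eqref{lambdamin}, and Lemma~\ref{fall} gives \eqref{trace}. Finally, apply Lemma~\ref{compact} to the constant sequence $(u,A)$. We get an admissible pair $(u,A')$ with $|A\triangle A'|=0$, $\sigma_{A'}\le\sigma_A$ and $K_{A'}$ rectifiable. By minimality, $\sigma_{A'}=\sigma_A$.
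\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secMain}

Let $(u,A)$ be a weak minimizer and $\sigma=\sigma_A$. By Propositions \ref{weak} and \ref{global}, $u\in L^2$. We set
\[
\E(O)=\int_O\bigl(1+|e(u)|^2\bigr)dx .
\]
All radii in this section are smaller than a constant $r_0$, chosen so that \eqref{upper}, \eqref{lower} and Theorem~\ref{korn} apply to the balls that occur. Our aim is to show that a point where the defect tends to zero does not belong to $\spt\sigma$.

\subsection{Defect and energy below a good ball}

\begin{lemma}\label{down}
There is $\delta_2>0$ such that, if $d(B(x,2r))\le\delta_2$, then
\[
d(B(x-te_N,r))\le C\,d(B(x,2r))\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
Let $B=B(x,r)$. Since $(B-te_N)\sm A\subset(B\sm A)-te_N$, the volume term is controlled.

Next, $\HH$-a.e.\ $y\in B\sm A$ is the center of a ball of radius $s\le r$ with $\sigma(B(y,s))\ge cs^{N-1}$. For $y\in K_A$ this is the standard lower bound for upper densities. For $y\in A^0$, choose $s$ so that $A$ fills half of $B(y,s)$, and use the relative isoperimetric inequality. By Vitali's lemma, $B\sm A$ is covered, up to an $\HH$-null set, by balls whose radii satisfy $\sum s_i^{N-1}\le C\sigma(2B)$. Their translates cover almost all of $K_A\cap(B-te_N)$, and we conclude by \eqref{upper}.
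\end{proof}

Thanks to Lemma~\ref{poincare}, the decay of the elastic energy requires only the equilibrium equation, and no change of the film.

\begin{lemma}\label{decay}
There are $\tau\in(0,1)$ and $\delta_3>0$ such that $\E(\tau B)\le\tau^{N-1/2}\E(B)$ for every ball $B\subset\{x_N>-1\}$ with $d(B)\le\delta_3$.
\end{lemma}

\begin{proof}
Fix $\tau<1/(2L)$ and suppose that the estimate fails for balls whose defects tend to zero. Rescale them to $B_1$ and multiply the displacements by constants. We obtain solids $A_k$ with $d(B_1)\to0$, which satisfy \eqref{trace} in $B_1$ with $\Lambda\le1$. We also obtain $u_k\in\U(A_k)$ and numbers $\eta_k$ with
\[
\int_{B_1}\bigl(\eta_k^2+|e(u_k)|^2\bigr)=1,\qquad\int_{B_\tau}\bigl(\eta_k^2+|e(u_k)|^2\bigr)>\tau^{N-1/2}.
\]
By minimality,
\begin{equation}\label{EL}
\int_{A_k}\mathbf C(e(u_k)-E_k):e(w)\,dx=0\qquad\text{for all $w\in\U(A_k)$ with compact support in $B_1$.}
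\end{equation}
Here $E_k$ is $\eta_k$ times a fixed matrix times the indicator of a half-space. We may assume that $E_k\to E_\infty$ in $L^2(B_1)$, with $|E_\infty|\le C$.

Apply Theorem~\ref{CCS} with $p=2$ and subtract rigid motions on $A_k$. Along a subsequence, $u_k\to v$ in measure and $e(u_k)\rightharpoonup e(v)$, with $v\in H^1(B_1)$. By \eqref{fit}, the rigid motions of the good balls of radius $1/L$ in $B_1$ remain bounded. So \eqref{Ls} bounds $u_k$ in $L^s(B_{1/L})$ with $s>2$, and $u_k\to v$ in $L^2(B_{1/L})$.

Test \eqref{EL} with $\varphi(u_k-v)\mathbf 1_{A_k}$, where $\varphi\ge0$ is a cut-off function supported in $B_{1/L}$. This gives
\[
\int_{A_k}\varphi\,W(e(u_k)-e(v))\,dx\to0 ,
\]
so $e(u_k)\to e(v)$ in $L^2(B_\tau)$. Also, $\operatorname{div}\mathbf C(e(v)-E_\infty)=0$ in $B_1$. The interior $L^p$ estimates for this system, with $p=8N$, give $\int_{B_\tau}|e(v)|^2\le C\tau^{N-1/4}$. Hence $\tau^{N-1/2}\le C\tau^{N-1/4}$, which is false for small $\tau$.
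\end{proof}

\subsection{Filling a column}

A \emph{column} is a set $D=\Delta_s\times(-\infty,z)$, where $\Delta_s\subset\T$ is an open ball of radius $s$. We write $D^\rho$ for its open $\rho$-neighborhood. The competitor below heals all voids and cuts in a column at once, so it is a film. Its displacement is a Whitney-type interpolation of rigid motions, as in \cite{CCI,LL}.

\begin{lemma}\label{fill}
Let $\alpha=1/(2N-2)$. There is $\eps_0>0$ with the following property. Let $D$ be a column, $0<\eps\le\eps_0$ and $M\ge1$. Assume that $d(B(y,\rho))\le\eps$ for all $y\in D^\rho$, and that $\E(B(y,\rho))\le M\rho^{N-1}$ whenever such a ball meets $\{x_N\ge0\}$. Then
\[
\sigma(D)\le CM\eps^\alpha\sigma(D^{2\rho}).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the bad set.} Let $\delta_4$ be a small constant, and take $\eps_0$ much smaller. For $y\in D^\rho$ define
\[
\varrho(y)=\sup\{t\le\rho:\sigma(B(y,t))>\delta_4t^{N-1}\},
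\]
with $\sup\emptyset=0$. Then $\varrho\le\rho_*:=(\eps/\delta_4)^{2\alpha}\rho$, and we may assume that $40L\rho_*\le\rho$. By the relative isoperimetric inequality and the continuity of the volume fraction in $t$,
\begin{equation}\label{above}
d(B(y,t))\le C\delta_4\qquad\text{for }\varrho(y)<t\le\rho .
\end{equation}
In particular, $\varrho>0$ at all points of $D^\rho\cap A^0$ and at $\HH$-a.e.\ point of $D^\rho\cap K_A$. Let
\[
\omega(x)=\sup_{y\in D^\rho}\Bigl(\varrho(y)-\frac{|x-y|}{4L}\Bigr)^+,\qquad O=\{\omega>0\}=\bigcup_yB(y,4L\varrho(y)).
\]
The open set $O$ contains $\HH$-almost all of $D^\rho\sm A$. Since $\sigma$ vanishes in the substrate, $O\subset\{x_N>-\rho\}$.

By Vitali's lemma, $O$ is covered by balls $B(y_i,20L\varrho_i)$, where $\varrho_i=\varrho(y_i)>0$ and the balls $B(y_i,\varrho_i)$ are disjoint. Since $\sigma(B(y_i,\varrho_i))\ge\delta_4\varrho_i^{N-1}$, we have $\sum\varrho_i^{N-1}\le C\sigma(D^{2\rho})$. By \eqref{above}, Lemma~\ref{decay} can be iterated at $y_i$. It gives
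\[
\E(B(y_i,20L\varrho_i))\le CM(\varrho_i/\rho)^{1/2}\varrho_i^{N-1}.
\]
Summing over $i$, we find
\begin{equation}\label{badset}
\E(O)+\rho^{-1}|O|\le CM\eps^\alpha\sigma(D^{2\rho}).
\end{equation}

\emph{Step 2: the new film.} Write $D=\Delta_s\times(-\infty,z)$. By the coarea formula there is $t\in(0,\rho/4)$ such that the concentric column $D'=\Delta_{s+t}\times(-\infty,z+t)$ satisfies $\HH(\partial D'\sm A)\le C|O|/\rho$. The set $\tilde A=A\cup D'$ is a film, $|\tilde A\sm A|\le|O|$, and
\begin{equation}\label{gain}
\sigma_{\tilde A}(X)\le\sigma(X)-\sigma(D)+C|O|/\rho .
\end{equation}

\emph{Step 3: the new displacement.} The function $\omega$ is $1/(4L)$-Lipschitz. We can therefore find balls $B_j=B(x_j,\omega_j)$, with $\omega_j=\omega(x_j)$, such that the balls $\frac14B_j$ cover $O$, while the balls $LB_j$ lie in $O$ and have bounded overlap. The covering is locally finite in $O$. Let $(\varphi_j)$ be a partition of unity on $O$ with $\spt\varphi_j\subset\frac12B_j$ and $|\nabla\varphi_j|\le C/\omega_j$.

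Let $\mathcal J$ be the set of indices $j$ such that $B_j$ meets $D'$. For $j\in\mathcal J$ we have $x_j\in D^\rho$ and $\varrho(x_j)\le\omega_j\le\rho_*$. Hence $d(LB_j)\le C\delta_4$, and \eqref{single} gives, with $b_j=a_{LB_j}$,
\begin{equation}\label{bj}
\int_{A\cap B_j}|u-b_j|^2dx\le C\omega_j^2\,\E(LB_j).
\end{equation}
Suppose that $i,j\in\mathcal J$ and that $\frac12B_i$ meets $\frac12B_j$. Then $B_i\cap B_j$ contains a ball of radius $\omega_j/4$, and $A$ fills at least half of it. Thus
\begin{equation}\label{bij}
\int_{B_j}|b_i-b_j|^2dx\le C\omega_j^2\,\E(LB_i\cup LB_j).
\end{equation}
Define
\[
\tilde u=\Bigl(u+\sum_{j\in\mathcal J}\varphi_j(b_j-u)\Bigr)\mathbf 1_{\tilde A}.
\]
Each function $\varphi_j(b_j-u)\mathbf 1_A$ belongs to $\U(A)$. By \eqref{bj}, their series converges in $L^2$ together with the symmetric gradients. So $\tilde u\mathbf 1_A\in\U(A)$ and $\int_{A\cap O}|e(\tilde u)|^2\le C\E(O)$. In $O\cap D'$, the function $\tilde u=\sum\varphi_jb_j$ is smooth. Since $\sum\nabla\varphi_j=0$ there, \eqref{bij} gives $\int_{O\cap D'}|e(\tilde u)|^2\le C\E(O)$. By \eqref{bj} we also have $\tilde u\in L^2$.

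Fix a direction $\xi$. On almost every line parallel to $\xi$, the set $D'\sm A$ is relatively closed and contained in $O$, where $\tilde u$ is smooth. Off this set, $\tilde u\cdot\xi$ is locally absolutely continuous. Hence the distributional symmetric gradient of $\tilde u$ in $D'$ belongs to $L^2$, and $\tilde u\in H^1(D')$ by Korn's inequality. It follows that $\tilde u=\tilde u\mathbf 1_A+\tilde u\mathbf 1_{D'\sm A}$ is in $GSBD_{\rm loc}$, with no jump in $D'$. It has no jump in $A$ either, because $A\subset A^1$. Thus $(\tilde u,\tilde A)$ is admissible.

As $\tilde u=u$ a.e.\ outside $O$, the elastic energy increases by at most $C\E(O)$. The lemma now follows from \eqref{lambdamin}, \eqref{gain} and \eqref{badset}.
\end{proof}

\subsection{Elimination of thin shafts}

\begin{proposition}\label{eliminate}
If $d(B(x_0,r))\to0$ as $r\to0$, then $x_0$ belongs to a column $D$ with $\sigma(D)=0$.
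\end{proposition}

\begin{proof}
Write $x_0=(x_0',\zeta)$. We may assume that $\zeta\ge0$. All balls $\Delta_s$ below are centered at $x_0'$. By Lemma~\ref{down},
\[
\eps(r):=\sup_{t\ge0}d(B(x_0-te_N,3r))\longrightarrow0\qquad\text{as }r\to0 .
\]
We can thus iterate Lemma~\ref{decay}, starting from a fixed scale, at all points $x_0-te_N$ of height at least $-1/2$. For all small $r$ and all these points, we obtain
\begin{equation}\label{ray}
\E(B(x_0-te_N,3r))\le C(x_0)r^{N-1/2}\le r^{N-1}.
\end{equation}

We claim that, for all small $r$ and every $\ell\ge r$, with $z=\zeta+r$,
\begin{equation}\label{claim}
\sigma\bigl(\Delta_r\times(-\infty,z-\ell)\bigr)=0\quad\Longrightarrow\quad\sigma\bigl(\Delta_{r/2}\times(-\infty,z-\ell/4)\bigr)=0 .
\end{equation}
The proof is an iteration of De Giorgi type. Set
\[
s_k=\frac{1+2^{-k}}2\,r,\qquad D_k=\Delta_{s_k}\times\Bigl(-\infty,\,z-\frac{1-2^{-k}}4\,\ell\Bigr),\qquad\beta_k=\frac{\sigma(D_k)}{r^{N-2}\ell}.
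\]
The assumption in \eqref{claim} gives $\beta_0\le C\eps(r)$. We may assume that all $\beta_k$ are positive. Let $\rho=2^{-k}r/100$, so that $D_{k+1}^{2\rho}\subset D_k$. Fix $y\in D_{k+1}^\rho$. For $0\le t\le2^{-k}\ell/20$, the cylinder
\[
P_t=\Delta_{s_k}\times(y_N+t+2\rho-r,\ y_N+t+2\rho)
\]
lies in $D_k$ and contains $B(y+te_N,2\rho)$. By averaging, one of these values of $t$ satisfies $\sigma(P_t)\le20\cdot2^k\beta_kr^{N-1}$. Since $\eps(r)$ is small, $A$ fills at least half of $P_t$. The relative isoperimetric inequality then gives $|P_t\sm A|\le Cr\sigma(P_t)$. Therefore
\[
d(B(y+te_N,2\rho))\le C^{k+1}\beta_k .
\]
As long as the right-hand side is small, Lemma~\ref{down} gives the same bound for $d(B(y,\rho))$, with a larger $C$. By \eqref{ray}, Lemma~\ref{fill} applies to $D_{k+1}$ with $M=(r/\rho)^{N-1}$. So there is $C_1\ge2$, independent of $r$ and $\ell$, such that
\[
\beta_{k+1}\le C_1^{k+1}\beta_k^{1+\alpha}\qquad\text{whenever }C_1^{k+1}\beta_k\le1 .
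\]
If $\beta_0$ is small, induction gives $\beta_k\le C_1^{-k/\alpha}\beta_0$. This proves \eqref{claim}.

In \eqref{claim} the radius is halved, while the depth is divided by four. Fix a small $r$ and set $r_j=2^{-j}r$, $\ell_0=\zeta+r$ and $\ell_{j+1}=\max(\ell_j/4,r_{j+1})$. The assumption in \eqref{claim} holds for $(r,\ell_0)$, because $\sigma$ vanishes in the substrate. The conclusion for $(r_j,\ell_j)$ implies the assumption for $(r_{j+1},\ell_{j+1})$. After finitely many steps $\ell_j=r_j$, and then $\sigma$ vanishes on $\Delta_{r_j/2}\times(-\infty,\zeta+3r_j/4)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Weak minimizers exist by Proposition~\ref{weak}. Let $(u,A)$ be one of them, and set $K=\spt\sigma$ and $\Omega=A^1\sm K$.

Outside $K$ the function $\mathbf 1_A$ is locally constant almost everywhere, so $\Omega$ is open. It contains $\{x_N<0\}$. By Proposition~\ref{eliminate}, $\Omega$ is stable under downward translations. Hence $\Omega=\Omega_h$ for a lower semicontinuous function $h\ge0$, which is bounded by Proposition~\ref{global}.

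Every ball centered on $K$ meets $A$ in a set of positive measure. By \eqref{lower}, $K\cap A^0=\emptyset$, so $K\sm K_A\subset A\subset A^1$. Moreover, $r^{1-N}\sigma(B(x,r))\to0$ at $\HH$-a.e.\ $x\notin K_A$ \cite[Section 2.9]{AFP}. If such a point is in $A^1$, its defect tends to zero, and Proposition~\ref{eliminate} shows that it is not in $K$. Therefore $\HH(K\sm K_A)=0$. Clearly $\HH(K_A\sm K)=0$ as well.

It follows that $\HH(A\triangle\Omega_h)=0$, $\sigma_{\Omega_h}=\sigma$ and $\partial\Omega_h=K$. Together with Proposition~\ref{weak}, this gives (ii). The displacement has no jump in the open set $\Omega_h$, so $u\in H^1_{\rm loc}(\Omega_h)$. Every competitor for \eqref{energy} with finite energy is an admissible pair, which gives (i). Finally, (iii) is Proposition~\ref{global}.
\end{proof}

\end{document}
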